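# Optimal concentration and Airy fluctuations for the arctic boundary of the ice model on three-bundle domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aggarwal proved that the frozen boundary of the ice model on a three-bundle domain of size $N$ lies within $\delta N$ of an explicit curve, outside an event of probability $K\exp(-\delta^{24}N/K)$, for $\delta>N^{-1/30}$. We replace the exponent $24$ by $3/2$, prove that $3/2$ is optimal, and reach the fluctuation scale $N^{1/3}$ along the whole curve. We also prove that the outermost paths converge to the Airy line ensemble. The main new input is a factorization of the inhomogeneous partition function. For alternating sign matrices we further prove that inward deviations have a cubic tail.

## 1. Introduction

### 1.1 The model

Let $A,B,C\ge0$ be integers and $N=A+B+C$. The three-bundle domain $\mathcal T_{A,B,C}$ is the union of three blocks of lattice points,

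$$\mathrm{SW}=[1,A+B]\times[1,A+C],\qquad \mathrm{SE}=[A+B+1,N+B]\times[1,A+C],$$

$$\mathrm{NE}=[A+B+1,N+B]\times[A+C+1,N+A].$$

For $1\le m\le A+B$, the north edge of $(A+B+1-m,A+C)$ is glued to the west edge of $(A+B+1,A+C+m)$. So the domain is made of $A+C$ horizontal lines, $B+C$ vertical lines and $A+B$ bent lines. A *configuration* is a set of occupied edges such that:

- at each vertex, the west and south edges contain as many occupied edges as the east and north edges;
- the left boundary edges of SW and the top boundary edges of NE are occupied, and the bottom and right boundary edges are empty;
- exactly one edge of each glued pair is occupied (the *defect*).

Let $\mathbb P$ be the uniform measure on the set $\Omega_{A,B,C}$ of configurations. This is the model of [1, §1.2]. For $A=B=0$ it is a uniform $N\times N$ alternating sign matrix (ASM).

The occupied edges form non-crossing up-right paths. Counting entrances and exits shows that exactly $A$ paths end at the top of SW. So the lowest $C$ paths run from the left of SW to the top of NE. Give the point $(i,j)$ the coordinates

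$$t=i+j-N-B-1,\qquad h=i-j-N-B+1 .$$

The south-east corner becomes the origin, and the domain lies in $h\le-|t|$. For $k\le C$, the $k$-th path from this corner is the graph of a function $h_k(t)$. We extend it beyond the domain by $h_k(t)=-|t|-2(k-1)$.

The frozen region at this corner consists of the vertices above the graph of $h_1$. The other corners are equivalent to this one by the rotation recalled in §2.

Write $(a,b,c)=(A,B,C)/N$, $\bar u=1-u$ and $L(u)=c+a\bar u+bu$. For $u\in[0,1]$ put

$$\gamma(u)=1-\sqrt{1-u\bar u}+\tfrac12\Big(L(u)-\sqrt{L(u)^2-4ab\,u\bar u}\Big),$$

$$\Lambda_u(t)=(1-2u)t-2N\gamma(u),\qquad \Phi(t)=\min_{u\in[0,1]}\Lambda_u(t),\qquad t_u=-N\gamma'(u).$$

The line $\Lambda_u$ touches $\Phi$ at $t_u$, and $\Phi(t)=-|t|$ outside $[t_0,t_1]$. Up to a unit translation, the graph of $\Phi$ over $[t_0,t_1]$ is the arc $N\mathfrak B_{\rm SE}$ of [1], whose parameter is $z=u/\bar u$.

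### 1.2 Known results

Cantini and Sportiello [7] introduced these domains and found their singly refined enumeration. Colomo and Sportiello [9] predicted the arctic curve. Aggarwal [1] proved the prediction, with the error bound quoted in the abstract. He noted that the doubly refined enumeration was not known. I know of no stronger result for three-bundle domains.

More is known for the square.

- Ayyer, Chhita and Johansson [4] found GOE fluctuations for the maximum of $h_1$.
- Li [13] obtained GUE fluctuations on the diagonal, by proving a conjecture of Colomo and Pronko.
- Liao [14] proved convergence to the Airy line ensemble.
- Bufetov and Obukhov [6] found the limit shape of the height function, with speed-$N^2$ bounds for macroscopic deviations.
- Liao and Zhang [15] extended the Airy limit to a range of six-vertex weights. They also proved outward large deviations, and tail bounds $Ke^{-s^{3/2}/K}$ on the scale $N^{1/3}$ away from the tangency points.

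In [15, §1.6], multi-bundle domains are listed as a future direction, and the cubic inward tail is listed as open.

### 1.3 New results

Fix $c_0>0$. Except in §2, we assume $C\ge c_0N$. The letter $K$ and the $O(\cdot)$ notation denote constants depending only on $c_0$, which may change from line to line.

**Theorem 1 (optimal concentration).**

(a) For all $t$ and all $s\ge0$,
$$\mathbb P\big(|h_1(t)-\Phi(t)|\ge sN^{1/3}\big)\le Ke^{-s^{3/2}/K}.$$

(b) For all $\delta\in(0,1]$,
$$\mathbb P\big(\|h_1-\Phi\|_\infty\ge\delta N\big)\le K\delta^{-1/2}e^{-\delta^{3/2}N/K}.$$

(c) If $N\ge2$ and $K(\log N/N)^{2/3}\le\delta\le1/K$, the probability in (b) is at least $e^{-K\delta^{3/2}N}$.

Applied at each corner, (b) gives the main theorem of [1] with $\delta^{24}$ replaced by $\delta^{3/2}$ and $N^{-1/30}$ replaced by $K(\log N/N)^{2/3}$.

**Theorem 2 (Airy limit).** Fix $u\in(0,1)$ and put
$$T=\big(2u\bar u\,\gamma''(u)^2N^2\big)^{1/3},\qquad H=\big(4u^2\bar u^2|\gamma''(u)|N\big)^{1/3},\qquad \mathcal L^N_k(x)=\frac{(h_k-\Lambda_u)(t_u+xT)}{H}.$$
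As $N\to\infty$, $(\mathcal L_k^N(x))_{k\ge1}$ converges in law, locally uniformly, to $(\mathcal A_k(x)-x^2)_{k\ge1}$, where $\mathcal A$ is the Airy line ensemble.

**Theorem 3 (cubic inward tail for ASMs).** If $A=B=0$, then for all $t$, $s\ge0$ and $\delta\in(0,1]$,
$$\mathbb P\big(h_1(t)\le\Phi(t)-sN^{1/3}\big)\le Ke^{-s^3/K},\qquad \mathbb P\big(\min(h_1-\Phi)\le-\delta N\big)\le K\delta^{-1/2}e^{-\delta^3N^2/K}.$$

The exponent $3$ is that of the left Tracy–Widom tail, so it is optimal by Theorem 2. We do not obtain the sharp constant. As in [1], possible interior frozen regions are not addressed.

The idea of probing $h_1$ with an independent random walk appears for the square in [15], as does the route from there to the Airy line ensemble. It builds on Sportiello's doubly refined tangent method and parallels an identity of Rains [18]. The new ingredients here are the factorization in Theorem 4, asymptotics that are uniform up to the tangency points (§3), and a probe made of many walks (§5).

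## 2. The inhomogeneous partition function

Let $\omega=e^{2\pi i/3}$ and $f(\xi,\eta)=(\xi-\omega\eta)/(1-\omega)$. Attach parameters $x_i$ to the horizontal lines (bottom line first), $y_j$ to the vertical lines (rightmost first), and $w_k$ to the bent lines. A vertex with horizontal parameter $\xi$ and vertical parameter $\eta$ has weight

- $f(\xi,\eta)$ if it is empty or full,
- $f(\eta,\xi)$ if one path goes straight through it,
- $\sqrt\xi\sqrt\eta$ if one path turns there.

These are the standard trigonometric weights with $\Delta=1/2$. Let $Z_{A,B,C}(x;y;w)$ be the weighted sum over $\Omega_{A,B,C}$, divided by the square roots of all $2N$ parameters. Let $\mathsf s_N$ be the Schur polynomial in $2N$ variables of the partition $(N-1,N-1,\dots,1,1,0,0)$.

**Theorem 4.** We have $Z_{A,B,C}=3^{-N(N-1)/2}\,\mathsf s_N(x,y,w)\,P_{A,B,C}$, where
$$P_{A,B,C}=\sum_{\substack{I\subset\{1,\dots,A+B\}\\|I|=A}}\ \prod_{k\in I,\,l\notin I}\frac{\omega-\omega^2}{w_k-w_l}\ \prod_{k\in I}\prod_{j=1}^{B+C}f(y_j,w_k)\ \prod_{l\notin I}\prod_{i=1}^{A+C}f(w_l,x_i).$$

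For $A=B=0$ this is the Okada–Stroganov formula [17]. Sums of the type $P$ occur in Zinn-Justin's work [20] on the Razumov–Stroganov conjecture.

*Proof.* We use the Izergin–Korepin interpolation method.

**Rotation** ([1, §2.1]). Direct occupied edges up or right, and empty edges down or left. Cut off NE, give it a counterclockwise quarter turn, place it on top of SW, and reverse its arrows. The defect now lies between NE and SE. Then give the whole picture a counterclockwise quarter turn and reverse all arrows.

This is a bijection $\Omega_{A,B,C}\to\Omega_{B,C,A}$ taking the south-west corner to the south-east corner. Reversing arrows preserves the three classes of vertices. A quarter turn exchanges the first two classes and also exchanges $\xi$ and $\eta$. Hence
$$Z_{A,B,C}(x;y;w)=Z_{B,C,A}(w;x;y).\tag{2.1}$$

**Recurrences for $Z$.** The usual Yang–Baxter argument [12] for two adjacent rows shows that $Z$ is symmetric in the $x_i$. By (2.1) it is also symmetric in the $y_j$ and in the $w_k$. A horizontal line has $N+B$ vertices and an odd number of turns, so $Z$ is a polynomial in $x_1$ of degree less than $N+B$.

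Set $(x_1,y_1)=(\omega^2v,\omega v)$. Then $f(x_1,y_1)=0$, so the south-east corner vertex must be a turn. All other vertices of the bottom row and last column are then straight. Their weights have the form
$$f(z,x_1)=\frac{z-v}{1-\omega},\qquad f(y_1,z)=\frac{z-v}{1-\omega^2}.\tag{2.2}$$
Write $\Pi=\prod(z-v)$, the product over the $2N-2$ unspecialized parameters. Since $(1-\omega)(1-\omega^2)=3$,
$$Z_{A,B,C}=3^{1-N}\Pi\cdot\frac{\prod_k(w_k-v)}{(1-\omega)^B(1-\omega^2)^A}\,Z_{A,B,C-1}.\tag{2.3}$$
Here $Z=0$ if an index equals $-1$. By (2.1), at $(w_1,x_1)=(\omega^2v,\omega v)$ we have
$$Z_{A,B,C}=3^{1-N}\Pi\cdot\frac{\prod_j(y_j-v)}{(1-\omega)^C(1-\omega^2)^B}\,Z_{A-1,B,C}.\tag{2.4}$$

**Recurrences for the product.** No exponent in the alternant for $\mathsf s_N$ is $2\bmod3$. So $\mathsf s_N$ vanishes when three variables equal $v,\omega v,\omega^2v$. Now $\mathsf s_N(z_1,\dots,z_{2N-2},\omega v,\omega^2v)$ has degree at most $2N-2$ in $v$, and equals $\mathsf s_{N-1}(z)\prod z_i$ at $v=0$. It therefore equals $\Pi\,\mathsf s_{N-1}(z)$. This accounts for the factor $3^{1-N}\Pi$.

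The sum $P$ is symmetric in $w$ with at most simple poles at $w_k=w_l$, so it is a polynomial. By (2.2) it produces the fraction in (2.3), term by term. The formula for $P_{A,B,-1}$ gives $0$, since every term is $O(1/w_1)$ as $w_1\to\infty$.

Under the specialization in (2.4), only terms with $1\in I$ survive. Their factors involving $w_1$ or $x_1$ multiply to $(-\omega)^B(1-\omega)^{-B-C}\prod_j(y_j-v)$, which is the fraction in (2.4).

**Induction on $N$.** The case $N=0$ is trivial. If $A+C\ge1$, both sides have degree less than $N+B$ in $x_1$. They agree at the $N+B$ points $\omega y_j$ and $\omega^2w_k$, so they are equal. The case $A=C=0$ follows from (2.1), since $P_{0,B,0}=P_{B,0,0}=1$. ∎

## 3. An exponential moment formula

A *lattice path* is a function $g$ on an integer interval, with steps $\pm1$ and $g(t)\equiv t \pmod 2$, interpolated linearly. Write $g\succ g'$ if $g>g'$ at all half-integers. This means that $g\ge g'$ and the two paths share no edge. Thus $h_1\succ h_2\succ\cdots$.

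A *$\theta$-walk* has independent steps equal to $\pm1$ with probabilities $e^{\mp\theta}/(2\cosh\theta)$. A down step has probability $u(\theta)=1/(1+e^{-2\theta})$, and the mean step is $1-2u(\theta)=-\tanh\theta$.

The *probe* with parameters $(\tau,\theta_-,\theta_+)$ is a two-sided walk $S$, independent of the configuration, with $S(\tau)=0$. Its steps $S(t+1)-S(t)$ are those of a $\theta_-$-walk for $t<\tau$ and of a $\theta_+$-walk for $t\ge\tau$. Put
$$X=\max_t\,(h_1(t)-S(t)).$$
The maximum is attained in $[-2N,2N]$, since $h_1=-|t|$ outside this interval.

**Proposition 5.** Uniformly in $\tau\in\mathbb Z$ and $\theta_\pm\in\mathbb R$ with $\sigma=\theta_--\theta_+\in[-1,1]$,
$$\mathbb E\,e^{\sigma X}=(1+O(|\sigma|))\exp\int_{\theta_+}^{\theta_-}\Lambda_{u(\theta)}(\tau)\,d\theta .$$

The proof occupies the rest of this section.

### 3.1 Reduction to a partition function

Moving the junction from $0$ to $\tau$ multiplies the law of the steps by $(\cosh\theta_+/\cosh\theta_-)^\tau e^{-\sigma(S(\tau)-S(0))}$. It also adds $S(\tau)-S(0)$ to $X$. So both sides of Proposition 5 are multiplied by $(\cosh\theta_+/\cosh\theta_-)^\tau$, and we may take $\tau=0$.

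Put $p=u(\theta_-)$, $r=u(\theta_+)$ and
$$\beta=\frac1{1+\omega^2p},\qquad \beta'=\frac1{1+\omega\bar r},\qquad x=(1+\omega p)\beta,\qquad y=(1+\omega^2\bar r)\beta'.$$
Then
$$f(1,x)=\beta,\quad f(x,1)=\bar p\beta,\quad f(y,1)=\beta',\quad f(1,y)=r\beta',\quad f(x,y)=(r-p)\beta\beta'.$$
Evaluate $Z_{A,B,C+1}$ at $x_1=x$, $y_1=y$, with all other parameters equal to $1$, and define
$$F(p,r)=\frac{Z_{A,B,C+1}}{\beta^{N+B}\beta'^{\,N+A}\,|\Omega_{A,B,C}|}.$$

The domain $\mathcal T_{A,B,C+1}$ is $\mathcal T_{A,B,C}$ with an extra bottom row and an extra last column. A configuration on it consists of an element of $\Omega_{A,B,C}$ and one more path $g+2\succ h_1$, where $g=-|t|$ for large $|t|$.

If $g\not\equiv-|t|$, then $g<-|t|$ exactly on an interval $(-\ell,\ell')$ with $\ell,\ell'\ge1$. The new row then has $\ell$ empty vertices and the new column has $\ell'$, counting the corner in both. Hence
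$$F(p,r)=1+(r-p)\,\mathbb E\sum_{g\not\equiv-|t|,\ g+2\succ h_1}\bar p^{\,\ell-1}r^{\ell'-1}.\tag{3.1}$$

Let $M\ge0$ be the largest integer with $S-2M+2\succ h_1$. Then $-2M\le X\le2-2M$. For $m\ge1$, the path $g_m=\min(S-2m,-|t|)$ almost surely equals $-|t|$ for large $|t|$. It satisfies $g_m+2\succ h_1$ exactly when $m\le M$.

For a given $g$ with $g(0)=-2m$, we have $g_m=g$ exactly when $S-2m=g$ on $[-\ell,\ell']$. This event has probability
$$p^m\bar p^{\,\ell-m}\,\bar r^{\,m}r^{\ell'-m}=q^{-m}\bar p^{\,\ell}r^{\ell'},\qquad q=\frac{\bar pr}{p\bar r}=e^{-2\sigma}.$$
Since $1-q^{-1}=(r-p)/(\bar pr)$, formula (3.1) becomes
$$F=1+(1-q^{-1})\,\mathbb E\sum_{m=1}^Mq^m=\mathbb E\,q^M=e^{O(|\sigma|)}\,\mathbb E\,e^{\sigma X}.$$
As $du=2u\bar u\,d\theta$, it remains to prove, uniformly for $p,r\in(0,1)$, that
$$F(p,r)=(1+O(|r-p|))\exp\int_p^r\frac{N\gamma(u)}{u\bar u}\,du.\tag{3.2}$$
For bounded $N$ this is immediate from (3.1), so we take $N$ large.

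### 3.2 A hypergeometric estimate

For $A,B\ge1$ and $\mathsf L=C+A\bar r+Br$, define
$$V_{A,B,C}(r)=\sum_{j=0}^A\frac{(-A)_j(B)_j}{(-A-C)_j\,j!}r^j,\qquad \chi_{A,B,C}(r)=\frac{2AB}{\mathsf L+\sqrt{\mathsf L^2-4ABr\bar r}}.$$
The polynomial $V$ has positive coefficients. Let $\eta_{A,B,C}=V'/V$. With $\chi=0$ when $AB=0$, we have
$$N\gamma(u)=u\bar u\,\big(\chi_{N,N,N}(u)+\chi_{A,B,C}(u)\big).\tag{3.3}$$

**Lemma 6.** Let $N$ be large, and let $A,B,C\in[1,2N]$ be any integers with $C\ge c_0N/2$. Uniformly on $[0,1]$,
$$\eta=\chi+O(AB/N^2),\qquad \eta'=O(AB/N).$$

*Proof.* The hypergeometric equation gives
$$r\bar r(\eta'+\eta^2)-(\mathsf L+r)\eta+AB=0.$$
Put $d=\sqrt{(\mathsf L+r)^2-4ABr\bar r}\ge C$ and $\tilde\chi=2AB/(\mathsf L+r+d)$. Then $\tilde\chi$ solves the same equation with the derivative term deleted. Also $\tilde\chi-\chi=O(AB/N^2)$ and $\tilde\chi'=O(AB/N)$.

Since $\eta=\tilde\chi$ at $r=0$ and $r=1$, we can write $\eta=\tilde\chi+r\bar r\psi$ with $\psi$ smooth. The equation becomes
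$$d\psi-(r\bar r\psi)^2=\eta'=\tilde\chi'+(1-2r)\psi+r\bar r\psi'.$$
Choose $\mu=K_1AB/N^2$, with $K_1$ a constant such that $|\tilde\chi'|\le d\mu/2$. Then $|\psi(1)|<\mu$.

Suppose $|\psi|=\mu$ somewhere. At the last such point $\psi\psi'\le0$. Multiplying the equation by $\psi$ there gives $d/2\le1+\mu$, which is false for large $N$. So $|\psi|<\mu$, and both claims follow. ∎

### 3.3 The two factors

By Theorem 4, $F=F_1F_2$. Here $F_1$ is the function $F$ of the square $\mathcal T_{0,0,N}$, and up to constant factors
$$F_1\propto(\beta\beta')^{-N}\mathsf s_{N+1}(x,y,1^{2N}),\qquad F_2\propto\beta^{-B}\beta'^{-A}P_{A,B,C+1}.$$
By (3.1), $F_1(p,p)=F_2(p,p)=1$. If $AB=0$ then $F_2=1$, and that factor can be ignored. We show that
$$F_i(p,r)=U_i(p)V_i(r)Q_i(p,r),\qquad Q_i(p,p)\ge1/K,\qquad|\partial_rQ_i|\le K,\tag{3.4}$$
for some functions $U_i$, with $V_1=V_{N,N+1,N}$ and $V_2=V_{A,B,C-1}$. Dividing by $F_i(p,p)=1$ gives
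$$F_i(p,r)=(1+O(|r-p|))\,V_i(r)/V_i(p).$$
Then Lemma 6 and (3.3) give (3.2).

**The factor $F_1$.** By Zeilberger's theorem [19], the number of ASMs of size $N+1$ whose last column has its $1$ in position $j+1$ is proportional to $\binom{N+j}N\binom{2N-j}N$. So (3.1) gives $F_1(0,r)=V_1(r)$ and $F_1(p,1)=V_1(\bar p)$. Note that $p=0$ means $x=1$, and $r=1$ means $y=1$.

For a Schur polynomial $\mathsf s$ in $n$ variables, put $\phi(x)=(x-1)^{n-1}\mathsf s(x,1^{n-1})$. Expanding the alternant along two rows gives (see [11, §3])
$$\mathsf s(x,y,1^{n-2})\propto\frac{(x\partial_x-y\partial_y)\,\phi(x)\phi(y)}{(x-y)\,((x-1)(y-1))^{n-2}}.$$
In our case $n=2N+2$, and
$$\phi(x)\propto p^{2N+1}\beta^{3N+1}V_1(\bar p),\qquad \phi(y)\propto\bar r^{\,2N+1}\beta'^{\,3N+1}V_1(r).$$
With $\varsigma=\omega-\omega^2$, we also have
$$\varsigma x\partial_x=(1-p\bar p)\partial_p,\qquad \varsigma y\partial_y=(1-r\bar r)\partial_r,\qquad\frac{(x-1)(y-1)}{x-y}=\frac{-\varsigma}{1/p+1/\bar r-1}.$$
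Substituting, and writing $\eta=V_1'/V_1$, we obtain the form (3.4) with
$$Q_1=1-\frac{N(p-r)+(1-p\bar p)\eta(\bar p)+(1-r\bar r)\eta(r)}{(2N+1)(1/p+1/\bar r-1)}.$$
The function $(1/p+1/\bar r-1)^{-1}$ and its $r$-derivative are bounded by $1$. So Lemma 6 bounds $\partial_rQ_1$. It also gives
$$Q_1(p,p)=1-\frac{p\bar p\,(\eta(p)+\eta(\bar p))}{2N+1}=\sqrt{1-p\bar p}+O(1/N).$$

**The factor $F_2$.** Put $w_k=(1+\omega^2s_k)/(1+\omega s_k)$. Then
$$f(w_k,x)=\frac{\beta(1-ps_k)}{1+\omega s_k},\quad f(y,w_k)=\frac{\beta'(1-rs_k)}{1+\omega s_k},\quad\frac{\omega-\omega^2}{w_k-w_l}=\frac{(1+\omega s_k)(1+\omega s_l)}{s_l-s_k}.$$
Let $G(s)=(1-s)^{B+C}(1-rs)/(1-ps)=\sum G_ns^n$. Up to a constant, $F_2$ is the limit as all $s_k\to0$ of
$$\sum_I\frac{\prod_{k\in I}G(s_k)}{\prod_{k\in I,l\notin I}(s_l-s_k)}=\pm\frac{\det\big[1,s_k,\dots,s_k^{B-1},G(s_k),\dots,s_k^{A-1}G(s_k)\big]_k}{\prod_{k<l}(s_l-s_k)}.$$
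The limit is $\pm\det[G_{B+i-j}]_{i,j=1}^A=\pm\mathsf s_{(B^A)}[G]$. The brackets mean that the generating series of the complete symmetric functions is specialized to $G$.

We now use standard identities from [16, Ch. I]. If $\nu^c$ is the complement of $\nu$ in the rectangle $(B^A)$, then
$$\mathsf s_{(B^A)}[G]=\sum_{\nu\subset(B^A)}\mathsf s_\nu\Big[\frac{1-rs}{1-ps}\Big]\,\mathsf s_{\nu^c}\big[(1-s)^{B+C}\big].$$
The first factor is $(p-r)p^i(-r)^j$ for the hook $\nu=(i+1,1^j)$, and it vanishes for all other nonempty $\nu$.

Put $m=A+C$. For this hook, the hook-content formula and the identity $\mathsf s_{\nu^c}(1^A)=\mathsf s_\nu(1^A)$ give
$$\frac{\mathsf s_{\nu^c}[(1-s)^{B+C}]}{\mathsf s_{(B^A)}[(1-s)^{B+C}]}=\frac{\prod_{z=-j}^i\rho(z)}{(i+j+1)\,i!\,j!},\qquad\rho(z)=\frac{(z+A)(z-B)}{z+m}.$$
Note that $\rho(B)=\rho(-A)=0$. So for $i\le B$, $j\le A$ and $i+j\ge1$, the coefficient of $p^ir^j$ in $F_2$ is
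$$\frac{(A)_i(-B)_i}{(m)_i\,i!}\cdot\frac{(-A)_j(B)_j}{(-m)_j\,j!}\cdot\frac{i\rho(-j)+j\rho(i)}{(i+j)\rho(0)}.$$
Since $\rho(z)-CN/(z+m)$ is affine, the last factor equals
$$1-\frac{\kappa\, ij}{(m+i)(m-j)},\qquad \kappa=\frac{CN}{AB}\ge c_0 .$$
Therefore
$$F_2=m^{-2}\big[(m+p\partial_p)(m-r\partial_r)-\kappa\,p\partial_p\,r\partial_r\big]\ {}_2F_1(-B,A;m+1;p)\,V_2(r).$$
By the reflection formula for terminating series, ${}_2F_1(-B,A;m+1;p)$ is a positive multiple of $V_{B,A,C}(\bar p)$. So $F_2$ has the form (3.4) with
$$Q_2=(1-\xi_1)(1-\xi_2)+\kappa\xi_1\xi_2,\qquad\xi_1=\frac pm\,\eta_{B,A,C}(\bar p),\qquad\xi_2=\frac rm\,\eta_{A,B,C-1}(r).$$
By Lemma 6, $\xi_1$, $\xi_2$ and $\xi_2'$ are $O(AB/N^2)$, so $|\partial_rQ_2|\le K$. Since $\chi_{B,A,C}(\bar p)=\chi_{A,B,C}(p)$, we have $\xi_1-\xi_2=O(AB/N^3)$ at $r=p$. Hence
$$Q_2(p,p)=(1-\xi_1)^2+\kappa\xi_1^2+O(1/N)\ge\frac\kappa{1+\kappa}+O(1/N).$$
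This proves (3.4) and Proposition 5. ∎

## 4. Concentration

### 4.1 Bridge ensembles

A *bridge ensemble* on a finite interval is the uniform measure on $k$-tuples of lattice paths with prescribed endpoints and $g_1\succ\dots\succ g_k\succ g$. The *floor* $g$ is a given lattice path or $-\infty$. In a *relaxed* ensemble, the inequalities are imposed only at a given set of half-integers.

**Gibbs property.** Let $k<C$. Replace $h_1,\dots,h_k$ inside an interval by any paths with the same endpoints and $g_1\succ\dots\succ g_k\succ h_{k+1}$. The new paths lie between $h_{k+1}$ and $-|t|$, so they avoid the defect. The path $h_{k+1}$ also prevents them from turning outside the domain. So the result is a configuration. Hence, given everything else, $h_1,\dots,h_k$ form a bridge ensemble with floor $h_{k+1}$.

The same holds between the first and last integer times, in a fixed window, at which $h_k$ is on or above a fixed line. Indeed, this random interval does not depend on the values in its interior.

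**Lemma 7.** Bridge ensembles, relaxed or not, are stochastically increasing in their endpoints and floor, and satisfy the FKG inequality.

*Proof.* Maxima and minima of lattice paths are lattice paths, and these operations preserve strict inequalities at a half-integer. Let $\Omega$ and $\Omega'$ be the state spaces for the lower and higher data. Then $\Omega\wedge\Omega'\subset\Omega$ and $\Omega\vee\Omega'\subset\Omega'$.

For an increasing set $E$, the four functions theorem [3] gives $|\Omega\cap E|\,|\Omega'|\le|\Omega|\,|\Omega'\cap E|$. Also $\Omega$ is a distributive lattice, so FKG holds. ∎

**Lemma 8.** Consider an ensemble of $k$ paths, relaxed or not, on an interval of length $n$. Let $\Lambda$ be a line with slope in $[-1,1]$, and let $d\ge1$. Each conclusion below fails with probability at most $4ke^{-d^2/(4n)}$.

1. If all endpoints are $\ge\Lambda$, then all paths stay $\ge\Lambda-7kd$.
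2. If all endpoints and the floor are $\le\Lambda$, then all paths stay $\le\Lambda+7kd$.

*Proof.* Let $Y_t$ be the deviation of a single uniform bridge on $[0,n]$ from its chord. Then $Y_t/(n-t)$ is a martingale. The Azuma–Hoeffding inequality on $[0,n/2]$ and time reversal give $\mathbb P(\max|Y|\ge d)\le4e^{-d^2/(4n)}$.

Let $\hat\Lambda$ be the lattice path with $\Lambda\le\hat\Lambda<\Lambda+2$. For (2), use Lemma 7 to raise the endpoints of $g_j$ to $\hat\Lambda+2(k+1-j)\lceil d\rceil$. Independent bridges that stay strictly within $d$ of their chords satisfy all constraints and the conclusion. Conditioning on the constraints only increases the probability of this event.

For (1), remove the floor and lower the endpoints to $\hat\Lambda-2j\lceil d\rceil$. ∎

### 4.2 Basic estimates

The polynomial $L^2-4ab\,u\bar u$ has degree at most two and is nonnegative on $\mathbb R$, so its square root is convex. On $[0,1]$ the polynomial is at least $c^2$. Hence $3/4\le-\gamma''\le K$ and $|\gamma'''|\le K$. By Taylor's formula,
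$$\Lambda_v(t)-\Lambda_u(t)=-2(v-u)(t-t_u)+N|\gamma''(\tilde u)|(v-u)^2\tag{4.1}$$
for some $\tilde u$ between $u$ and $v$.

Let $0<\varepsilon\le1$, $u=u(\theta)$ and $\tau=\lfloor t_u\rfloor$. Let $W$ be a $\theta'$-walk started at $0$, with $|\theta'-\theta|\le\varepsilon/2$. Hoeffding's lemma and the supermartingale maximal inequality give
$$\mathbb P\big(|W(t)-(1-2u)t|>\varepsilon t+d\text{ for some }t\ge0\big)\le2e^{-\varepsilon d}.\tag{4.2}$$

If $|\theta_\pm-\theta|\le\varepsilon$ and $|\sigma|\le\varepsilon$, then Proposition 5 and (4.1) give
$$\mathbb E\,e^{\sigma(X-\Lambda_u(\tau))}\le Ke^{K\varepsilon^3N}.\tag{4.3}$$

Take $(\theta_-,\theta_+)=(\theta,\theta-\varepsilon)$. By Jensen's inequality, (4.3) remains true with $S$ replaced by its mean, which is $\Lambda_u(t)-\Lambda_u(\tau)$ for $t\le\tau$. The choice $(\theta+\varepsilon,\theta)$ treats $t\ge\tau$. Thus
$$\mathbb E\exp\big(\varepsilon\max(h_1-\Lambda_u)\big)\le Ke^{K\varepsilon^3N}.\tag{4.4}$$
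This also holds for $u\in\{0,1\}$, since $h_1\le-|t|$.

### 4.3 The inward bound

Let $N^{-1/3}\le\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ is a small constant. Put
$$D=\varepsilon^2N,\qquad\lambda=\varepsilon^3N\ge1 .$$
Fix $k<C$. Call an event *likely* if it fails with probability at most $Ke^{-k\lambda}$. Consider three statements.

- **(U)** For each $u\in[0,1]$, it is likely that $h_k\le\Lambda_u+KD$ everywhere.
- **(L)** For each $u\in[\varepsilon,1-\varepsilon]$, it is likely that $h_k(t)\ge\Lambda_u(t)-\varepsilon|t-t_u|-KD$ for some integer $t$.
- **(G)** For each constant $R\ge1$ there is $K_R$ with the following property. Take a bridge ensemble of $k$ paths on an interval of length at most $R\varepsilon N$, with endpoints on or above a line $\Lambda$ of slope in $(-1,1)$. Then it is likely that its top path stays above $\Lambda-K_RD$.

**Lemma 9.** If (U), (L) and (G) hold, then $\mathbb R$ is covered by at most $K/\varepsilon$ deterministic intervals, on each of which it is likely that $h_1\ge\Phi-KD$.

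*Proof.* By (U) at $u\pm\varepsilon$ and (4.1), it is likely that $h_k\le\Lambda_u-2\varepsilon|t-t_u|+KD$ everywhere. The point supplied by (L) then satisfies
$$|t-t_u|\le K\varepsilon N,\qquad h_k(t)\ge\Lambda_u(t)-KD.\tag{4.5}$$

Let $K_1$ be a large constant and $u_*=(K_1+1)\varepsilon$. Take $u\in[u_*,1-u_*]$. Since $dt_u/du$ is of order $N$, the points (4.5) for the parameters $u\pm K_1\varepsilon$ lie on opposite sides of $J_u=[t_{u-\varepsilon},t_{u+\varepsilon}]$. They lie in a fixed window of length $R\varepsilon N$ about $t_u$. By (4.1), $h_k\ge\Lambda_u-K_2D$ at both points.

Apply the Gibbs property and (G) between the first and last times in the window at which $h_k\ge\Lambda_u-K_2D$. It is then likely that $h_1\ge\Lambda_u-KD\ge\Phi-KD$ on $J_u$. At most $K/\varepsilon$ such intervals cover $[t_{u_*},t_{1-u_*}]$.

The function $h_1(t)-t$ is nonincreasing. Also $\Phi(t)\le t$, and $\Phi(t_{u_*})-t_{u_*}\ge-KD$ by (4.1) with $v=0$. So the bound at $t_{u_*}$ implies the bound for all $t\le t_{u_*}$. The other half-line is symmetric. ∎

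### 4.4 Proof of Theorem 1

**Parts (a) and (b).** Take $k=1$. Statement (U) follows from (4.4) and Markov's inequality. Statement (G) is Lemma 8 with $d=2\sqrt RD$.

For (L), take $\theta_\pm=\theta\pm\varepsilon/2$, so that $\sigma=-\varepsilon$. By (4.3), it is likely that $X\ge\Lambda_u(\tau)-KD$. By (4.2), it is likely that $S(t)\ge(1-2u)(t-\tau)-\varepsilon|t-\tau|-D$ for all $t$. At a maximizer of $h_1-S$ we have $h_1=X+S$, which gives (L). So Lemma 9 applies.

In the other direction, (4.1) gives $\Lambda_u\le\Phi+KD$ on $J_u$ for every $u\in[\varepsilon,1-\varepsilon]$. By (U), it is likely that $h_1\le\Phi+KD$ on $J_u$. Outside $[t_0,t_1]$ we always have $h_1\le\Phi$.

Thus $|h_1-\Phi|\le KD$ fails with probability at most $Ke^{-\lambda}$ at a given point. It fails somewhere with probability at most $K\varepsilon^{-1}e^{-\lambda}$. Since $|h_1-\Phi|\le4N$, we need only consider deviations $\delta N$ with $\delta\le4$. Take $\varepsilon=\sqrt{\delta/K'}$ with $K'$ large. If $\varepsilon<N^{-1/3}$, the claimed bounds are trivial. Otherwise the above gives (b), and it gives (a) with $\delta=sN^{-2/3}$.

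**Part (c).** Take $u=1/2$, so that $\Lambda_{1/2}$ is constant, and $\theta_\pm=\mp\varepsilon/2$. Then $\mathbb Ee^{-\varepsilon S(t)}=1$ for every integer $t$. Put $Y=\max h_1-\Lambda_{1/2}$, and note that $Y\le\max(h_1-\Phi)$. By Proposition 5 and (4.1),
$$\tfrac12e^{\lambda/K_1}\le\mathbb E\,e^{\varepsilon(X-\Lambda_{1/2})}\le\sum_{|t|\le2N}\mathbb E\,e^{\varepsilon(Y-S(t))}=(4N+1)\,\mathbb E\,e^{\varepsilon Y}.$$
If $\lambda\ge K\log N$, this gives $\mathbb Ee^{\varepsilon Y}\ge2e^{\lambda/(2K_1)}$. By (4.4), $\mathbb Ee^{2\varepsilon Y}\le e^{K\lambda}$. The Paley–Zygmund inequality yields $\mathbb P(Y\ge D/(2K_1))\ge e^{-K\lambda}$. Take $\varepsilon^2=2K_1\delta$. ∎

## 5. The cubic tail

We replace the single probe by about $\lambda$ probes. The following lemma bounds the cost of keeping them apart.

**Lemma 10.** Let $n\ge1$, $0<\varepsilon\le1$ and $\Delta=\lceil1/\varepsilon\rceil$. There are $\alpha_1<\dots<\alpha_n$ in $[\varepsilon/4,\varepsilon/2]$ with the following property. For any $\theta$, let $W_j$ be independent $(\theta+\alpha_j)$-walks started at $0$. With probability at least $e^{-31n^2}$, for all $t\ge0$ the numbers $W_j(t)-2j\Delta$ strictly decrease in $j$, and
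$$|W_j(t)-(1-2u(\theta))t|\le\varepsilon t+47n/\varepsilon\quad\text{for all }j.$$

*Proof.* Take $3n$ walks, with parameters $\theta_j=\theta+\varepsilon/4+\varepsilon j/(12n)$, and put $g_j=W_j-2j\Delta$. As in the Karlin–McGregor argument, consider
$$\det\big[e^{-\theta_ig_j(t)}\big]\prod_je^{\theta_jg_j(t)}.$$
Each term of its expansion is a martingale. The expression vanishes at the first collision. Before that time it is bounded, by the rearrangement inequality. If there is no collision it tends to $1$, since the gaps tend to infinity.

So the probability of no collision is the initial value, which by the Vandermonde formula is
$$\prod_{i<j}\big(1-e^{-2\Delta(\theta_j-\theta_i)}\big)\ge\prod_{d\ge1}\big(1-e^{-d/(6n)}\big)^{3n}\ge e^{-3\pi^2n^2}\ge e^{-30n^2}.$$

Call a walk bad if the event in (4.2) occurs with $d=35n/\varepsilon$. The probability that at least $n$ walks are bad is at most $2^{3n}(2e^{-35n})^n\le\frac12e^{-30n^2}$.

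So with probability at least $\frac12e^{-30n^2}$ there is no collision, and the first and last thirds each contain a walk that is not bad. These two walks enclose the middle third. Since $6n\Delta\le12n/\varepsilon$, the middle third has the required properties. ∎

**Proof of Theorem 3.** Let $A=B=0$, and keep the notation of §4.3. Put $n=\lceil\lambda\rceil$ and $k=n+1$, so that $k\le3\lambda\le N/2$. We verify (U), (G) and (L) for this $k$. Since $k\lambda\ge\varepsilon^6N^2$, Lemma 9 then gives the theorem with the choice of $\varepsilon$ made in §4.4.

In the square, $h_N=-|t|-2(N-1)$ is deterministic. So $(h_1,\dots,h_{N-1})$ is itself a bridge ensemble on $[-N,N]$, and Lemma 7 applies to the whole model. This is where we use the absence of a defect.

**Proof of (U).** Let $0\le j<k$. Given $h_1,\dots,h_j$, the path $h_{j+1}+2j$ is the top path of a square of size $N-j$, conditioned on a decreasing event. The tangent line for that square is $\Lambda_u+2j\gamma(u)\le\Lambda_u+2j$. By FKG and (4.4),
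$$\mathbb P\big(\max(h_{j+1}-\Lambda_u)>KD\ \big|\ h_1,\dots,h_j\big)\le e^{-\lambda}.$$
If $h_k$ exceeds $\Lambda_u+KD$, then so do all earlier paths. Multiplying the $k$ bounds gives (U).

**Proof of (G).** Let $\Lambda$ have slope $1-2u(\theta)$. Start the $k$ walks of Lemma 10 at the left end of the interval. Space them $2\Delta$ apart, about $K_R'D$ below $\Lambda$.

Let $E$ be the event that they are ordered by $\succ$ on the interval and that all their endpoints lie below $\Lambda$. Since $k/\varepsilon\le3D$, Lemma 10 gives $\mathbb P(E)\ge e^{-31k^2}$ if $K_R'$ is large.

Given $E$ and the endpoints, the walks form a bridge ensemble with lower data than the given one. If its top path goes below $\Lambda-R'D$, then every walk does. By Lemma 7, independence and (4.2), the given top path goes below $\Lambda-R'D$ with probability at most
$$e^{31k^2}\big(2e^{-(R'-K_R'')\lambda}\big)^k .$$
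This is at most $e^{-k\lambda}$ for a large constant $R'$.

**Proof of (L).** Let $u=u(\theta)$ and $\tau=\lfloor t_u\rfloor$, and put
$$\Gamma(t)=\Lambda_u(t)-\varepsilon|t-\tau|-RD.$$
Its slopes lie in $(-1,1)$. Let $g_*$ be the lattice path with $\Gamma\le g_*<\Gamma+2$. It suffices to show that $\mathbb P(h_k\le g_*)\le e^{-k\lambda}$ for a large constant $R$. The constants below do not depend on $R$.

Take $\alpha_1,\dots,\alpha_{2n}$ from Lemma 10. Let $S_j$ be the probe with parameters $(\tau,\theta-\alpha_j,\theta+\alpha_j)$. Define measures on two-sided lattice paths by
$$\nu_j=\varepsilon\sum_{m\equiv\tau\ (2)}e^{-2\alpha_j(m-g_*(\tau))}\,\mathrm{Law}(S_j+m).$$
On an interval $[t',t'']$ containing $\tau$, the $\nu_j$-weight of a path $g$ is proportional to $e^{(\theta-\alpha_j)g(t')-(\theta+\alpha_j)g(t'')}$. So under $\nu_j$ the path is uniform given its values outside any finite interval.

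For a lattice path $h$, define
$$\mathcal Z_{i,j}(h)=(\nu_i\otimes\dots\otimes\nu_j)\{g_i\succ\dots\succ g_j\succ h\}.$$
This is decreasing in $h$. We need four estimates.

*(i) One path.* The condition $S_j+m\succ h$ forces $m\ge\max(h-S_j)\ge h(\tau)$. Summing a geometric series and using (4.3), we get
$$\mathcal Z_{j,j}(g_*)\le K,\qquad\mathbb E\,\mathcal Z_{j,j}(h_1)\le e^{(K-R/2)\lambda}.$$
In particular $\mathcal Z_{n+1,2n}(g_*)\le K^n$.

*(ii) Many paths above $g_*$.* Restrict the $j$-th sum to the $\Delta$ values
$$m=g_*(\tau)+(108n-4j)\Delta+2i,\qquad0\le i<\Delta.$$
Each has weight at least $\varepsilon e^{-216n}$, and $\varepsilon\Delta\ge1$. Apply Lemma 10 on both sides of $\tau$, with $-\theta$ in place of $\theta$ on the left. With probability at least $e^{-Kn^2}$, the $2n$ paths are strictly ordered and lie strictly above $g_*$. Hence $\mathcal Z_{1,2n}(g_*)\ge e^{-Kn^2}$.

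*(iii) Submultiplicativity.* We claim that
$$\mathbb E\,\mathcal Z_{1,n}(h_1)\le\prod_{j=1}^n\mathbb E\,\mathcal Z_{j,j}(h_1).$$
Restrict $\nu_{j+1}\otimes\dots\otimes\nu_n\otimes\mathbb P$ to the families $g_{j+1}\succ\dots\succ g_n\succ h_1\succ\dots\succ h_N$, and normalize it. Condition on everything except the top $N-1$ paths inside $[-N,N]$.

These paths form a bridge ensemble whose endpoints and floor are at least those of the original square. Outside $[-N,N]$ we have $g_{j+1}\ge-|t|$. So $g_{j+1}$ stochastically dominates the original $h_1$. The ratio $\mathbb E\mathcal Z_{j,n}(h_1)/\mathbb E\mathcal Z_{j+1,n}(h_1)$ is the mean of $\mathcal Z_{j,j}(g_{j+1})$, so it is at most $\mathbb E\mathcal Z_{j,j}(h_1)$. The claim follows.

*(iv) Comparison on $\{h_k\le g_*\}$.* Sample $g_{n+1}\succ\dots\succ g_{2n}\succ g_*$ from the normalized restriction of $\nu_{n+1}\otimes\dots\otimes\nu_{2n}$. Outside a long interval, $g_*\ge-|t|=h_1$. Given $h_k\le g_*$, Lemma 7 on that interval shows that these $n$ paths dominate $h_1,\dots,h_n$. Therefore, on this event,
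$$\mathbb E\big[\mathcal Z_{1,n}(h_1)\,\big|\,h_k\big]\ge\frac{\mathcal Z_{1,2n}(g_*)}{\mathcal Z_{n+1,2n}(g_*)}\ge e^{-Kn^2}.$$

Together, these estimates give
$$\mathbb P(h_k\le g_*)\le\exp\big(Kn^2+(K-R/2)n\lambda\big),$$
which is at most $e^{-k\lambda}$ for large $R$. ∎

## 6. The Airy limit

We use three known facts.

- **(F1)** Aggarwal and Huang [2], rescaled by $\sqrt2$. Let $\mathcal L_1>\mathcal L_2>\cdots$ have the Brownian Gibbs property with variance $2$. Suppose that for each $\epsilon>0$ there is $\mathfrak K$ with $\mathbb P(|\mathcal L_1(x)+x^2|\le\epsilon x^2+\mathfrak K)\ge1-\epsilon$ for all $x$. Then $\mathcal L$ has the law of $(\mathcal A_k(x)-x^2+\mathfrak lx+\mathfrak c)_k$, with $(\mathfrak l,\mathfrak c)$ independent of $\mathcal A$.
- **(F2)** The process $\mathcal A_1$ is stationary, with the Tracy–Widom tail $\mathbb P(\mathcal A_1(0)>s)\sim e^{-4s^{3/2}/3}/(16\pi s^{3/2})$.
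- **(F3)** Let $\mathcal B$ be an independent two-sided Brownian motion of variance $2$. Then $\sup_x(\mathcal A_1(x)-x^2-\mathcal B(x))$ has the Baik–Rains law [8], which has mean zero [5].

Constants may now depend on $u$. We describe paths in the rescaled coordinates of Theorem 2, rounding intervals to the lattice. Since $4u\bar uT/H^2=2$, uniform bridges with convergent rescaled endpoints converge to Brownian bridges of variance $2$.

Since $T^2=N|\gamma''(u)|H$, (4.1) shows that the rescaled $\Phi$ converges to $-x^2$. So Theorem 1(a) gives, with $K$ independent of $x$,
$$\limsup_N\mathbb P\big(|\mathcal L_1^N(x)+x^2|\ge s\big)\le Ke^{-s^{3/2}/K}.\tag{6.1}$$
Applying (4.4) at $u\pm H/T$ with $\varepsilon=N^{-1/3}$, and then (4.1), gives
$$\mathbb P\Big(\sup_x\big(\mathcal L_1^N(x)+2|x|\big)\ge s\Big)\le Ke^{-s/K}.\tag{6.2}$$
Steps 1–3 follow the method of Corwin and Hammond [10].

**Step 1: every curve is locally bounded in probability.** Upper bounds follow from (6.2). Fix $k\ge1$. Let $\Lambda$ be the chord of $-x^2$ over $[x_0-R,x_0+R]$, raised by $R$. By (6.1), $\mathcal L_1^N\le\Lambda$ at both endpoints with high probability.

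Suppose also that $\mathcal L^N_{k+1}\le\Lambda$ on the whole interval. Then Lemma 8(2), with $d=RH$, gives
$$\mathcal L_1^N(x_0)\le-x_0^2-R^2+(7k+1)R$$
with high conditional probability. By (6.1) this is improbable. So the probability that $\mathcal L_{k+1}^N\le\Lambda$ on the whole interval tends to $0$ as $N\to\infty$ and then $R\to\infty$, uniformly in $x_0$.

Use this with $x_0=\pm(M+R)$. With high probability, $\mathcal L^N_{k+1}\ge-(M+2R)^2$ at points of $[-M-2R,M+2R]$ on both sides of $[-M,M]$. Lemma 8(1), applied between the first and last such points, bounds $\mathcal L_{k+1}^N$ below on $[-M,M]$.

**Step 2: the acceptance probability.** Fix $k$, and let $I_0=[-M,M]$ and $I=[-M-1,M+1]$. Take independent bridges on $I_0$ with the endpoints of $h_1,\dots,h_k$. Let $\mathcal Y$ be the conditional probability that they satisfy $g_1\succ\dots\succ g_k\succ h_{k+1}$. We claim that
$$\lim_{\delta\to0}\limsup_N\mathbb P(\mathcal Y\le\delta)=0.\tag{6.3}$$

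Condition on the endpoints on $I$ and on the floor. By Step 1 we may assume that the endpoints lie in $[-R,R]$ and that the floor is at most $R$. Let $\mathbb Q$ be the relaxed ensemble on $I$ with no constraints inside $I_0$. Let $E$ be the event that the omitted constraints hold.

The true conditional law is $\mathbb Q(\cdot\mid E)$. Under it, $\{\mathcal Y\le\delta\}$ has probability
$$\mathbb E_{\mathbb Q}[\mathcal Y;\,\mathcal Y\le\delta]/\mathbb Q(E)\le\delta/\mathbb Q(E).$$
So it suffices to bound $\mathbb Q(E)$ below in terms of $k$, $M$ and $R$, for large $N$.

Remove the floor and lower the endpoints of $g_j$ to $-R-j+o(1)$. By the invariance principle, independent bridges are then strictly ordered on $I$, and above $R$ on $I_0$, with probability at least some $2\kappa_0>0$. By Lemma 7, $\mathbb Q(g_k>R\text{ on }I_0)\ge2\kappa_0$.

By Lemma 8(2) there is $R'$ such that, with $\mathbb Q$-probability at least $\kappa_0$, we have $g_k>R$ on $I_0$ and $g_k\le R'$ on $I$. Given such a $g_k$, the other $k-1$ paths form a relaxed ensemble of the same type, with floor $g_k\le R'$. Induction on $k$ bounds $\mathbb Q(E)$ below and proves (6.3).

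**Step 3: subsequential limits.** Let $\tilde{\mathcal L}^N$ be the $k$ independent bridges of Step 2. For every event $E$ concerning $k$ curves on $I_0$, the Gibbs property gives
$$\mathbb P(\mathcal L^N\in E)\le\mathbb P(\mathcal Y\le\delta)+\delta^{-1}\mathbb P(\tilde{\mathcal L}^N\in E).$$
By Step 1, (6.3) and the invariance principle, $\mathcal L^N$ is tight. The same inequality shows that, on $I_0$, the first $k$ curves of any subsequential limit $\mathcal L$ are absolutely continuous with respect to a mixture of independent Brownian bridges. The difference of two independent Brownian bridges almost surely does not have minimum exactly $0$. Hence $\mathcal L$ is strictly ordered.

Suppose that the endpoints and floors of bridge ensembles converge to strictly ordered data. For the limiting Brownian bridges, non-intersection has positive probability, and touching without crossing has probability zero. The relation $\succ$ lies between strict and weak ordering. So the ensembles converge to non-intersecting Brownian bridges. By Skorokhod representation and dominated convergence, $\mathcal L$ has the Brownian Gibbs property.

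By (6.1), (F1) applies. Since (6.1) is uniform in $x$, we have $\mathfrak l=0$. It remains to show that $\mathfrak c=0$.

**Step 4: $\mathfrak c\le0$.** Fix $\mu>0$. Apply Proposition 5 with $\tau=\lfloor t_u\rfloor$, $\sigma=\mu/H$ and $\theta_\pm=\theta\mp\sigma/2$, where $u=u(\theta)$. By (4.1),
$$\log\mathbb E\,e^{\sigma(X-\Lambda_u(\tau))}=\frac{N|\gamma''(u)|(2u\bar u)^2\sigma^3}{12}+o(1)=\frac{\mu^3}{12}+o(1).$$
Since $X\ge h_1(\tau)$, Fatou's lemma gives $\mathbb Ee^{\mu\mathfrak c}\cdot\mathbb Ee^{\mu\mathcal A_1(0)}\le e^{\mu^3/12}$.

By (F2) at $s=\mu^2/4$, we have $\mathbb Ee^{\mu\mathcal A_1(0)}\ge e^{\mu^3/12}/(K\mu^3)$ for large $\mu$. So $\mathbb Ee^{\mu\mathfrak c}\le K\mu^3$, which forces $\mathfrak c\le0$ almost surely.

**Step 5: $\mathbb E\mathfrak c\ge0$.** At fixed $N$ and $\tau$, the variable $X$ is bounded and depends on finitely many steps. In Proposition 5, subtract $1$, divide by $\sigma$ and let $\sigma\to0$. For $\theta_\pm=\theta$ this gives $\mathbb EX=\Lambda_u(\tau)+O(1)$. Thus
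$$X^N:=\frac{X-\Lambda_u(\tau)}H=\sup_x\big(\mathcal L_1^N(x)-\mathcal B^N(x)\big)$$
has mean tending to $0$. Here $\mathcal B^N$ is the centered, rescaled probe, which converges to $\mathcal B$.

By (6.2), and by (4.2) with $\varepsilon=H/T$, the variables $\sup_x(\mathcal L^N_1-\mathcal B^N+|x|)$ have uniformly exponential upper tails. So the maximizers are tight, and the positive parts of $X^N$ are uniformly integrable. Along our subsequence, $X^N$ therefore converges in law to $\sup(\mathcal L_1-\mathcal B)$. Fatou's lemma and (F3) give
$$0=\lim\mathbb EX^N\le\mathbb E\sup(\mathcal L_1-\mathcal B)=\mathbb E\,\mathfrak c .$$
With Step 4 this gives $\mathfrak c=0$, and Theorem 2 follows. ∎

## References

1. A. Aggarwal, Arctic boundaries of the ice model on three-bundle domains, *Invent. Math.* 220 (2020); arXiv:1812.03847.
2. A. Aggarwal, J. Huang, Strong characterization for the Airy line ensemble, arXiv:2308.11908.
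3. R. Ahlswede, D. E. Daykin, An inequality for the weights of two families of sets, their unions and intersections, *Z. Wahrsch. Verw. Gebiete* 43 (1978).
4. A. Ayyer, S. Chhita, K. Johansson, GOE fluctuations for the maximum of the top path in alternating sign matrices, *Duke Math. J.* 172 (2023).
5. J. Baik, E. M. Rains, Limiting distributions for a polynuclear growth model with external sources, *J. Stat. Phys.* 100 (2000).
6. A. Bufetov, E. Obukhov, The limit shape of uniform alternating sign matrices, arXiv:2612.02173; announced in arXiv:2609.16994.
7. L. Cantini, A. Sportiello, A one-parameter refinement of the Razumov–Stroganov correspondence, *J. Combin. Theory A* 127 (2014).
8. S. Chhita, P. L. Ferrari, H. Spohn, Limit distributions for KPZ growth models with spatially homogeneous random initial conditions, *Ann. Appl. Probab.* 28 (2018).
9. F. Colomo, A. Sportiello, Arctic curves of the six-vertex model on generic domains: the tangent method, *J. Stat. Phys.* 164 (2016).
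10. I. Corwin, A. Hammond, Brownian Gibbs property for Airy line ensembles, *Invent. Math.* 195 (2014).
11. V. Gorin, G. Panova, Asymptotics of symmetric polynomials with applications to statistical mechanics and representation theory, *Ann. Probab.* 43 (2015).
12. G. Kuperberg, Another proof of the alternating-sign matrix conjecture, *Int. Math. Res. Not.* (1996).
13. Y. Li, The Colomo–Pronko conjecture for frozen-corner alternating sign matrices, arXiv:2609.14351.
14. Y. Liao, The Airy line ensemble at the edge of uniform alternating sign matrices, arXiv:2609.20603.
15. Y. Liao, J. Zhang, Arctic edge fluctuations of the domain-wall six-vertex model, arXiv:2612.09921.
16. I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.
17. S. Okada, Enumeration of symmetry classes of alternating sign matrices and characters of classical groups, *J. Algebraic Combin.* 23 (2006); Yu. G. Stroganov, Izergin–Korepin determinant at a third root of unity, *Theoret. Math. Phys.* 146 (2006).
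18. E. M. Rains, A mean identity for longest increasing subsequence problems, arXiv:math/0004082.
19. D. Zeilberger, Proof of the refined alternating sign matrix conjecture, *New York J. Math.* 2 (1996).
20. P. Zinn-Justin, Proof of the Razumov–Stroganov conjecture for some infinite families of link patterns, *Electron. J. Combin.* 13 (2006).
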